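\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\sM}{\mathsf M}
\newcommand{\sT}{\mathsf T}
\newcommand{\sg}{\mathsf g}
\newcommand{\ba}{\mathbf a}
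\newcommand{\tp}{\mathrm{top}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tr}{tr}

\title[Long-time statistics in the resonant regime]{Long-time statistics of the nonlinear Schr\"odinger equation in the resonant regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cubic Schr\"odinger equation on the periodic box $[0,L]^3$ with Gaussian random data, in the regime where exact resonances drive the dynamics and the wave kinetic equation does not apply. As $L\to\infty$, the Fourier modes become independent Gaussian processes whose covariance solves Kraichnan's direct interaction equations. We prove this on the \emph{entire lifespan} of the solution of these equations, with no smallness assumption on the rescaled time or on the profile. The main step is a continuation principle: as long as the limiting spectrum stays bounded, so does the operator norm of the derivative of the resonant flow with respect to the random data, uniformly in $L$. The proof combines lattice point counting with Gaussian comparison inequalities and logarithm-free bounds for random matrices.
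\end{abstract}

\maketitle

\section{Introduction}

\subsection{The nonlinear Schr\"odinger equation on the torus}
Consider, on the torus $\mathbb T^3_L$ of size $L$,
\begin{equation}\label{NLS}\tag{NLS}
\boxed{-i\partial_t u+\frac1{2\pi}\Delta u=\epsilon^2|u|^2u.}
\end{equation}
Smooth data give global solutions \cite{Bo}, and the problem is to describe them over long times when $L$ is large. When $\epsilon$ is small and the Fourier coefficients of the data are samples of a smooth function, the answer is the continuous resonant equation. It was found by Faou, Germain and Hani \cite{FGH} in two dimensions, and by Buckmaster, Germain, Hani and Shatah \cite{BGHS} in higher dimensions.

Both works were motivated by wave turbulence \cite{Naz}. That theory concerns data with random phases, which their results do not cover:
\begin{equation}\label{data}
u_0(x)=\frac1{L^3}\sum_{K\in\Z^3_L}\sqrt{n_0(K)}\,g_K\,e(K\cdot x),\qquad \Z^3_L=(\Z/L)^3 .
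\end{equation}
Here the $g_K$ are independent standard complex Gaussians and $n_0\ge0$ is a fixed profile. The object of interest is the spectrum $\E|\widehat u_K(t)|^2$.

\subsection{Statistical dynamics on large domains}
Two time-scales compete.

\underline{The kinetic time-scale $T_{\rm kin}=L^6\epsilon^{-4}$}. This is the time at which the wave kinetic equation predicts a change of order one in the spectrum.

\underline{The revival time-scale $L^2$}. This is the period of the linear flow. Beyond it, only exact resonances accumulate.

The case $T_{\rm kin}\ll L^2$ is well understood. Following \cite{BGHS2,CG}, Deng and Hani derived the kinetic equation for $\epsilon^2=L^{3-\theta}$, $0<\theta<1$. They did so first up to a small multiple of $T_{\rm kin}$ \cite{DH1,DH2}, and then on the whole lifespan of its solution \cite{DH3}.

The opposite case $\epsilon\ll L$ is known as discrete wave turbulence, and contains the whole range of \cite{BGHS}. Deng, Nahmod and Yue \cite[Section 1.1.2]{DNY} proved that the solution stays close to the linear flow, up to a phase, until shortly before the time $L^4\epsilon^{-2}$. They left open whether any effective equation holds at that time. Dymov, Kuksin, Maiocchi and Vl\u{a}du\c{t} \cite{DKMV} analyzed the second order truncation of the perturbation series for a damped and driven version of the problem, and Faou and Mouzard \cite{FM} studied low order iterates in a related setting. We address the following question.

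\smallskip
{\it What is the statistical dynamics of \eqref{NLS} when exact resonances dominate, and does this description persist once perturbation theory around the initial data has ceased to converge?}

\subsection{The statistical time-scale and rough statement of results}
Set
\[
Z=\frac{\zeta(2)}{\zeta(3)}L^4,\qquad \lambda=Z^{-1/2},\qquad T_S=\frac{L^6}{\epsilon^2\sqrt Z}\sim\frac{L^4}{\epsilon^2},\qquad \Lambda=\frac{2T_S}{L^2},
\]
and define
\[
a_K(\tau)=\widehat u_K(t)\,e(-|K|^2t)\,\exp\big(-2i\epsilon^2L^{-3}\|u_0\|_{L^2}^2\,t\big),\qquad t=\tau T_S .
\]
We also write $a_k$ for $a_K$, where $k=LK\in\Z^3$. By conservation of mass, \eqref{NLS} becomes
\begin{equation}\label{profile}
\partial_\tau a=i\sum_{\omega\in\Z}e(-\omega\Lambda\tau)\,\cT_\omega(a,a,a)+i\,\cT_*(a,a,a),
\end{equation}
where $\cT_*(x^1,x^2,x^3)_k=-\lambda x^1_k\overline{x^2_k}x^3_k$ and
\[
\cT_\omega(x^1,x^2,x^3)_k=\lambda\sum_{\substack{z_1,z_2\ne0\\ z_1\cdot z_2=\omega}}x^1_{k+z_1}\,\overline{x^2_{k+z_1+z_2}}\;x^3_{k+z_2}.
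\]
The resonant sum $\cT_0$ has about $Z$ terms with random phases, which explains the choice of $T_S$. Its continuum counterpart is the operator of \cite{BGHS}, which we need only for real functions:
\[
\cT(f_1,f_2,f_3)(\xi)=\int_{\R^6}f_1(\xi+z_1)f_2(\xi+z_1+z_2)f_3(\xi+z_2)\,\delta(z_1\cdot z_2)\,dz_1dz_2 .
\]

Heuristically, a given mode feels a Gaussian force from the others, together with their delayed reaction to its own presence. Let $\cC(\tau,\sigma,\xi)$ be the covariance of the mode $\xi$, and let $\cG(\tau,\sigma,\xi)$ be its mean response at time $\tau$ to a kick at time $\sigma$. The covariance of the force and the reaction kernel should then be
\[
\Gamma=2\cT(\cC,\cC,\cC),\qquad \Sigma=2\cT(\cC,\cG,\cC)-4\cT(\cG,\cC,\cC),
\]
with all functions taken at the same pair of times. This gives the closed system
\begin{equation}\label{DIA}\tag{DIA}
\boxed{\begin{aligned}
\partial_\tau\cG(\tau,\sigma)&=\int_\sigma^\tau\Sigma(\tau,\rho)\,\cG(\rho,\sigma)\,d\rho,\qquad \cG(\sigma,\sigma)=1,\\
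\cC(\tau,\sigma)&=\cG(\tau,0)\cG(\sigma,0)\,n_0+\int_0^\tau\!\!\int_0^\sigma\cG(\tau,\rho)\cG(\sigma,\rho')\,\Gamma(\rho,\rho')\,d\rho'd\rho .
\end{aligned}}
\end{equation}
This is the direct interaction approximation of Kraichnan \cite{Kr}; see \cite{TKO} for its use as a formal closure for waves. Equations of this type, and the ``melonic'' diagrams behind them, are familiar from models with \emph{random} couplings \cite{BDG,DELRV}. Here the couplings are deterministic.

We justify \eqref{DIA} up to its breakdown time. The proof has two main ideas.

{\it 1)} We measure a random sequence $x$ by the operator norm of its derivative $Dx$ with respect to the Gaussian data. An inequality of Maurey and Pisier \cite{Pi} reduces the estimate of $\cT_0$ in this norm to a Gaussian random matrix, which we bound without logarithmic loss. The resonant system thus becomes an ordinary differential equation in a Banach space, with bounds independent of $L$.

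{\it 2)} We continue its solution by a chain of two linear estimates. The spectrum controls the growth of all but a small fraction of the singular values of $Da$. These in turn control the growth of the largest one, because the few exceptional singular directions have a negligible effect on the linearized operator. No expansion is carried across successive time intervals.

\subsection{Main results}
Fix $\ell>6$ and a continuous, compactly supported $n_0\ge0$. A \emph{solution of \eqref{DIA} on $[0,\tau_0]$} is a pair of real continuous functions, $\cC$ defined for $\tau,\sigma\in[0,\tau_0]$ and $\cG$ for $0\le\sigma\le\tau\le\tau_0$, such that $\langle\xi\rangle^\ell\cC$ and $\cG$ are bounded.

\begin{theorem}\label{main}
Let $\tau_0>0$ be arbitrary, and suppose that $(\cC,\cG)$ is a solution of \eqref{DIA} on $[0,\tau_0]$. Let $u$ solve \eqref{NLS} with data \eqref{data}, where $\epsilon=\epsilon(L)$ satisfies
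\begin{equation}\label{range}
0<\epsilon^2\le L^2(\log L)^{-10}.
\end{equation}
Then
\[
\lim_{L\to\infty}\ \sup_{0\le\tau\le\tau_0}\ \sup_{K\in\Z^3_L}\Big|\E|\widehat u_K(\tau T_S)|^2-\cC(\tau,\tau,K)\Big|=0 .
\]
More generally, for every $r\ge1$,
\begin{equation}\label{moments}
\E\prod_{j=1}^r a_{K_j}(\tau_j)\overline{a_{K'_j}(\tau'_j)}-\sum_{\pi\in\mathfrak S_r}\prod_{j=1}^r\mathbf 1_{K_j=K'_{\pi(j)}}\,\cC(\tau_j,\tau'_{\pi(j)},K_j)\longrightarrow0,
\end{equation}
uniformly in the frequencies and in the times $\tau_j,\tau_j'\in[0,\tau_0]$.
\end{theorem}

The second theorem shows that only an unbounded spectrum can end this description.

\begin{theorem}\label{lifespan}
There is $\tau^*\in(0,\infty]$ such that \eqref{DIA} has a unique solution on $[0,\tau_0]$ for every $\tau_0<\tau^*$. If $\tau^*<\infty$, then
$\sup_{\tau<\tau^*}\|\cC(\tau,\tau)\|_{X^\ell}=\infty$.
\end{theorem}

\begin{remark}
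By \eqref{moments}, chaos and Gaussianity propagate up to $\tau^*$. The case $r=2$ shows that $L^{-3}\sum_K\phi(K)|\widehat u_K(\tau T_S)|^2$ converges in probability to $\int\phi\,\cC(\tau,\tau)\,d\xi$ for every $\phi\in C_c(\R^3)$.
\end{remark}

\begin{remark}
The limit is never trivial if $n_0\ne0$. Take a ball of maximal radius in $\{n_0>0\}$ and a point $\xi$ on its boundary with $n_0(\xi)=0$. Then $\xi$ is a corner of a square whose other corners lie in the ball, so
$\cC(\tau,\tau,\xi)=2\tau^2\cT(n_0,n_0,n_0)(\xi)+o(\tau^2)$ is positive for small $\tau>0$. Since $T_S/T_{\rm kin}\sim\epsilon^2L^{-2}\to0$, the spectrum moves long before the kinetic equation predicts.
\end{remark}

\begin{remark}
On the unit torus, take $\epsilon=1$ and data $N^{-s-3/2}\sum_k\sqrt{n_0(k/N)}g_ke(k\cdot x)$. After rescaling, Theorem \ref{main} applies for every $s>-1/2$ and describes times of order $N^{2s+1}$. This answers the question of \cite{DNY} for the three-dimensional cubic equation, in their full range of $s$.
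\end{remark}

We do not decide whether $\tau^*$ is finite, we obtain no rate of convergence, and we do not treat the transition $\epsilon\sim L$. The dimension is used in an essential way in Theorem \ref{gauss}(2).

\subsection*{Notations}
We write $e(z)=e^{2\pi iz}$ and $\widehat u_K=\int_{\mathbb T^3_L}u\,e(-K\cdot x)\,dx$. Implicit constants and $C$ are independent of $L$, which is always large. The symbol $L^{a+}$ means $C_\delta L^{a+\delta}$ for every $\delta>0$.

\begin{itemize}
\item $\|f\|_{X^\ell}=\sup\langle\xi\rangle^\ell|f|$, and $\|f\|_Y=\sum_{q\in\Z^3}\sup_{q+[0,1)^3}|f|$. Both spaces consist of continuous functions.
\item A \emph{cube} is a set $Q_q=\{k\in\Z^3:k/L\in q+[0,1)^3\}$, and $x^{[q]}$ is the restriction of a sequence $x$ to $Q_q$.
\item For a matrix, $\|A\|$ is the operator norm, $\|A\|_{S^s}$ the Schatten norm, and $\|A\|_{(s)}=L^{-3/s}\|A\|_{S^s}$.
\item $\|\cdot\|_p$ is the $L^p$ norm in probability. For a random matrix it is applied to the operator norm.
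\item For a tensor $\cK$, the \emph{flattening} norm $\|\cK\|_{\mathbf a|\mathbf b}$ is the norm of the matrix with row indices $\mathbf a$ and column indices $\mathbf b$, as in \cite{DNY}.
\item $H=L^{1/6}$ and $\Xi=\exp\big((\log L)^{1/3}\big)$. The exponent $P$ always satisfies $\log L\le P\le(\log L)^4$.
\end{itemize}

\section{Lattice sums}\label{sec:count}

The \emph{height} of $z\in\Z^3\setminus\{0\}$ is $h(z)=|z|/\gcd(z)$. Let $\cR_\omega$ be the set of parallelograms $(k,k+z_1,k+z_1+z_2,k+z_2)$ in $\Z^3$ with $z_1,z_2\ne0$ and $z_1\cdot z_2=\omega$. Three corners determine the fourth. The elements of $\cR_0$ are rectangles with four distinct corners.

We use two standard facts. In both, $B$ is any ball of radius $O(L)$.

\underline{Planes.} A plane orthogonal to $z$ contains $\lesssim L^2/h(z)+L$ points of $B\cap\Z^3$. Indeed, their differences lie in $z^\perp\cap\Z^3$, which has covolume $h(z)$. If they span $z^\perp$, this lattice has a fundamental domain of diameter $O(L)$, and we compare areas. Otherwise the points are collinear.

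\underline{Spheres.} A sphere with center in $\frac12\Z^3$ and radius at most $L^{11}$ contains $\lesssim L^{1+}$ points of $B\cap\Z^3$, by fixing one coordinate and using the divisor bound. If the radius is $O(L)$, the number is $\lesssim L\log^2L$. This follows from Gauss's formula for sums of three squares and the bound $O(\sqrt{|d|}\log|d|)$ for the class number of discriminant $d$ \cite{Gr}.

\begin{lemma}\label{count}
Consider the elements of $\cR_\omega$ whose corners lie in four prescribed cubes in $\{|k|\le L^{10}\}$. The following bounds are uniform in $\omega$ and in the cubes.
\begin{enumerate}
\item[(i)] Given one corner, there are $\lesssim L^4$ elements.
\item[(ii)] Given two adjacent corners with difference $z$, there are $\lesssim L^2/h(z)+L$. Given two opposite corners, there are $\lesssim L^{1+}$.
\item[(iii)] Let $1\le h_0\lesssim L$. A ball of radius $O(L)$ contains $\lesssim Lh_0^2$ vectors of height at most $h_0$. Given one corner, $\lesssim L^3h_0$ rectangles have a side of height at most $h_0$.
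\item[(iv)] Assign the letters $m,l,i,j$ to the four corners, and fix $l\ne i$. There are $\lesssim L^{3+}$ pairs $(m,j)$ such that each of the triples $(m,l,j)$ and $(m,i,j)$ extends to a rectangle.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (ii) follows from the two facts above. For (iii), a primitive vector $z'$ with $|z'|\le h_0$ has $\lesssim L/|z'|$ multiples in the ball. Sum $L/|z'|$, respectively $(L/|z'|)(L^2/|z'|)$, over $z'$.

For (i), fix $z_1$ and replace $z_2$ by its difference with one solution. Then fix $z_2$ and do the same with $z_1$. The count is thus at most the number of orthogonal pairs of size $O(L)$, which is $\lesssim L^4$ by (iii).

For (iv), suppose first that $m,j$ are opposite. Subtracting $(l-m)\cdot(l-j)=0$ and $(i-m)\cdot(i-j)=0$ shows that $m+j$ lies on a given plane. Once $m+j$ is fixed, $m$ lies on a sphere. If $m,j$ are adjacent, put $z=m-j$. Up to exchanging $l$ and $i$, we have $(l-m)\cdot z=(i-j)\cdot z=0$, whence $(l-i)\cdot z=|z|^2$. So $z$ lies on a sphere, and then $m$ lies on a plane.
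\end{proof}

Since $\int\delta(z_1\cdot z_2)\,dz_1dz_2\lesssim1$ over any product of unit cubes, we have
\begin{equation}\label{Tbound}
\|\cT(f_1,f_2,f_3)\|_Y\lesssim\prod_j\|f_j\|_Y,\qquad
\|\cT(f_1,f_2,f_3)\|_{L^\infty}\lesssim\|f_1\|_{L^\infty}\|f_2\|_Y\|f_3\|_Y,
\end{equation}
and likewise with the roles of the $f_j$ permuted.

The only deeper arithmetic input is \cite[Theorem 5]{BGHS}, which rests on the circle method of \cite{HB}. It implies that for real $f_j\in C_c^\infty(\R^3)$,
\begin{equation}\label{circle}
\sup_{k}\Big|\lambda^2\sum_{(k,k_1,k_2,k_3)\in\cR_0}\prod_{j=1}^3f_j(k_j/L)-\cT(f_1,f_2,f_3)(k/L)\Big|\longrightarrow0 .
\end{equation}
(The $O(L^3)$ terms with $z_1=0$ or $z_2=0$, which are included there, are negligible.) By Lemma \ref{count}(i) and \eqref{Tbound}, this extends to $f_j\in C_c(\R^3)$.

\section{Sharp upper bounds on Gaussian matrices}\label{sec:gauss}

Fix four cubes as in Lemma \ref{count}, and assign the letters $k,l,i,j$ to the four corners in any order. Let $\sT^\omega_{klij}$ be $\lambda$ times the indicator of $\cR_\omega$. Let $\sT^\tp$ be the restriction of $\sT^0$ to the rectangles all of whose sides have height greater than $L/\Xi$.

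By Schur's test and Lemma \ref{count}, every flattening of $\sT^\omega$ with indices on both sides has norm $\lesssim1$. The flattenings of $\sT^\tp$ with two indices on each side have norm $\lesssim L^{-1+}$.

Let $\gamma_j,\gamma'_j$ be independent standard real Gaussians, and let $E_{kl}$ be the matrix units. This section proves the following two bounds.

\begin{theorem}\label{gauss}
\begin{enumerate}
\item Uniformly in the cubes, $\big\|\sum\sT^\tp_{klij}\gamma_i\gamma'_jE_{kl}\big\|_P\lesssim1$.
\item If the four cubes have fixed labels $q$, then
\[
\Big\|\sup_{\|w\|_{\ell^2}=1}\big\|\textstyle\sum\sT^\tp_{klij}\gamma_jw_lE_{ki}\big\|_{S^4}\Big\|_P\lesssim\Xi^CL^{-3/4}.
\]
\end{enumerate}
\end{theorem}

The matrix in (2) has size about $L^3$ and Hilbert--Schmidt norm about one. The bound says that its singular values are spread out almost evenly, for all $w$ at once.

\subsection{Creation and annihilation operators}
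The method of this subsection is that of \cite{BKNPW}; see \cite{BBvH} for related logarithm-free bounds. Put $c_j=\partial/\partial\gamma_j$ and $c_j^*=\gamma_j-c_j$. These are adjoint in $L^2$ of the Gaussian measure, and $[c_i,c_j^*]=\delta_{ij}$. For a polynomial $\psi$ of degree at most $d$, we have $\sum_j\|c_j\psi\|^2\le d\|\psi\|^2$. Hence, on vector-valued polynomials of degree at most $d$,
\begin{equation}\label{fock}
\Big\|\sum\cK\,E_{kl}\,c^*_{i_1}\cdots c^*_{i_r}c_{j_1}\cdots c_{j_{r'}}\Big\|\le(d+r)^{(r+r')/2}\|\cK\|_{k\mathbf i|l\mathbf j},
\end{equation}
as one sees by moving the $c^*$ to the other side of the scalar product.

Let $F$ be a real random matrix of size at most $L^C$, whose entries are polynomials of degree at most two. Suppose that multiplication by $F$ and by $F^T$ has norm at most $b$ on polynomials of degree at most $2P$. With $p=\lceil P/2\rceil$, we get $\E\tr(F^TF)^p\le L^Cb^{2p}$. Therefore $\|F\|_P\lesssim b$. Writing $\gamma_j=c_j+c_j^*$ and ordering the factors, we recover the noncommutative Khintchine inequalities
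\begin{align}
\Big\|\sum\cK_{klj}\gamma_jE_{kl}\Big\|_P&\lesssim\sqrt P\,\big(\|\cK\|_{kj|l}+\|\cK\|_{k|lj}\big),\label{nck1}\\
\Big\|\sum\cK_{klij}(\gamma_i\gamma_j-\delta_{ij})E_{kl}\Big\|_P&\lesssim P\big(\|\cK\|_{kij|l}+\|\cK\|_{ki|lj}+\|\cK\|_{kj|li}+\|\cK\|_{k|lij}\big).\label{nck2}
\end{align}
The second also covers $\gamma_i\gamma'_j$ in place of $\gamma_i\gamma_j-\delta_{ij}$.

\subsection{Proof of Theorem \ref{gauss}(1)}
Color the points of $\Z^3$ independently with four colors, and restrict each of $k,l,i,j$ to its own color. The corners of a rectangle are distinct, so the average of the restricted tensors is $4^{-4}\sT^\tp$. It therefore suffices to treat such a restriction $\sT$, whose four index sets are disjoint.

Expand $\gamma_i\gamma_j'=(c_i+c_i^*)(c'_j+c_j'^*)$. By \eqref{fock}, the two mixed terms have norm $\lesssim PL^{-1+}$ on polynomials of degree $O(P)$. The term with $c_ic_j'$ is the adjoint of a term like
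$\mathbf B=\sum\sT_{klij}E_{kl}c_i^*c_j'^*$,
so only $\mathbf B$ needs to be bounded. Move the creation operators to the left in
\[
\mathbf B^*\mathbf B=\sum\sT_{ml'ij}\sT_{mli'j'}\,E_{l'l}\;c_ic^*_{i'}\;c'_jc'^*_{j'} .
\]
Three kinds of terms appear.

\underline{Two contractions.} This is a diagonal matrix with entries $\lesssim\lambda^2L^4\lesssim1$.

\underline{One contraction, say $j=j'$.} The relevant flattening is the symmetric matrix $\sum_{m,j}\sT_{ml'ij}\sT_{mli'j}$, with rows $(l',i')$ and columns $(l,i)$. Since $l\ne i$, Lemma \ref{count}(iv) bounds its column sums by $\lambda^2L^{3+}$. The term is $\lesssim PL^{-1+}$.

\underline{No contraction.} The relevant flattening maps $(l,i,j)$ to $(l',i',j')$. It is the composition of $(i,j)\to(m,l')$ and $(m,l)\to(i',j')$. The term is $\lesssim P^2L^{-2+}$.

Hence $\|\mathbf B\|\lesssim1$. The transposed matrix is treated in the same way. \qed

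\subsection{Proof of Theorem \ref{gauss}(2)}
Write $\sT=\sT^\tp$, and $A\lessapprox B$ for $A\lesssim\Xi^CB$. Powers of $P$ are absorbed in this notation. The cubes lie in a ball of radius $O(L)$, so any two corners belong to $\lessapprox L$ rectangles in the support of $\sT$. We may assume that $w$ is real. We must prove $\|\Pi\|_\HS\lessapprox L^{-3/2}$, uniformly in $w$, for
\[
\Pi_{ii'}=\sum\sT_{mlij}\sT_{ml'i'j'}\,\gamma_j\gamma_{j'}\,w_lw_{l'} .
\]
All bounds on random quantities below are in $L^P$.

\underline{Terms with $l=l'$ or $i=i'$.} For fixed $l$, the flattenings of the three-index tensor $\sT_{mlij}$ have norm $\lessapprox\lambda L^{1/2}$. By \eqref{nck1}, the matrices $(\sum_j\sT_{mlij}\gamma_j)_{m,i}$ have norm $\lessapprox L^{-3/2}$. Taking the maximum over $l$ costs a constant, because $P\ge\log L$. So the part of $\Pi$ with $l=l'$ has operator norm $\lessapprox L^{-3}$. The same argument with $i$ fixed gives $\Pi_{ii}\lessapprox L^{-3}$. Both contributions have Hilbert--Schmidt norm $\lessapprox L^{-3/2}$.

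From now on $l\ne l'$ and $i\ne i'$. We split $\gamma_j\gamma_{j'}$ into its mean and a centered part.

\underline{The centered part.} View it as a matrix with rows $(i,i')$ and columns $(l,l')$, applied to $w\otimes w$, and use \eqref{nck2}. If $j$ goes with the rows and $j'$ with the columns, the flattening is the composition of $(l',j')\to(m,i')$ and $(m,l)\to(i,j)$. Its norm is $\lessapprox L^{-2}$, and likewise with $j,j'$ exchanged.

If both go with the rows, we apply Schur's test to the Gram matrix of the columns. Its row sum at $(l,l')$ is at most $\lambda^4$ times the number of $(m,\tilde m,i,j,i',j')$ with the following property: $(m,l,i,j)$ and $(m,l',i',j')$ are in the support of $\sT$, and $(\tilde m,i,j)$ and $(\tilde m,i',j')$ extend to rectangles. Put $z=\tilde m-m$. If the corners $m,l$ are adjacent, then $z\cdot(l-m)=0$. If they are opposite, then $z\cdot(l-\tilde m)=0$. The same equation holds with $l'$, so $z\perp l-l'$. Given $z\ne0$, the point $m$ lies on a plane orthogonal to $z$. The number of pairs $(m,\tilde m)$ is therefore
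\[
\lesssim L^3+\sum_{z\perp l-l',\ 0<|z|\lesssim L}L^2/h(z)\lesssim L^3\log L .
\]
There are $\lessapprox L^2$ choices of $(i,j,i',j')$. So the squared norm is $\lessapprox L^{-8+3+2}=L^{-3}$. The case where $j,j'$ both go with the columns is symmetric, and uses $i\ne i'$.

\underline{The mean.} The coefficient $\sum_{m,j}\sT_{mlij}\sT_{ml'i'j}$ is $\lessapprox L^{-3}$. Put $d=l'-l$. If the corners $l,i$ are adjacent, the coefficient vanishes unless $i'-i=d$ and $d\cdot l=d\cdot i$. If they are opposite, it vanishes unless $i'-i=-d$ and $d\cdot l'=d\cdot i$. In both cases $(i,i')$ determines $d$ and $c=d\cdot l$, and each $(d,c)$ arises from $\lesssim L^2$ pairs $(i,i')$. By Cauchy--Schwarz, the squared Hilbert--Schmidt norm is
\[
\lessapprox L^{-4}\sum_{d,c}\Big(\sum_{d\cdot l=c}|w_lw_{l+d}|\Big)^2
\le L^{-4}\sum_{l,l''}w_l^2w_{l''}^2\,\#\{d:d\cdot(l''-l-d)=0\}\lessapprox L^{-3}.
\]
The last step uses the bound for spheres of radius $O(L)$. \qed

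\section{Asymptotics of the resonant diagrams}\label{sec:diag}

To each ordered ternary tree we attach a random sequence by
\[
x_\bullet=a(0),\qquad x_{(\mathfrak t_1,\mathfrak t_2,\mathfrak t_3)}=\cT_0(x_{\mathfrak t_1},x_{\mathfrak t_2},x_{\mathfrak t_3}).
\]
Let $\cF$ be the space of formal finite linear combinations of trees, with coefficients independent of $L$. An element of $\cF$ defines, for every $L$, a random sequence supported in $\{|k|\lesssim L\}$. The operation $\cT_0$ acts on $\cF$ by grafting.

Freeze two arguments of $\cT_\omega$ at sequences $x,y$, and restrict the output and the three arguments to four cubes. The result is a linear or antilinear map, whose matrix we denote by $\sM_\omega(x,y)$. Up to conjugating $x$ or $y$, its entries are $\sum_{i,j}\sT^\omega_{klij}x_iy_j$. \emph{Whenever we write $\sM_\omega(x,y)$, the sequences $x,y$ are understood to be restricted to their cubes.} Put $\nu(x)=\sup_k\|x_k\|_2$.

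\begin{theorem}\label{diag}
Let $x,y\in\cF$.
\begin{enumerate}
\item There is $\cov(x,y)\in C_c(\R^3)$ such that $\E x_k\overline{y_k}-\cov(x,y)(k/L)\to0$ uniformly in $k$. A joint moment of fixed order of entries of elements of $\cF$ and their conjugates is given by Wick's formula up to $O(\lambda)$, uniformly in the indices.
\item Let $\sum\tau^ma^{(m)}$, $a^{(m)}\in\cF$, be the formal solution of $\partial_\tau a=i\cT_0(a,a,a)$ with $a^{(0)}=x_\bullet$. Then $\sum\tau^m\sigma^{m'}\cov(a^{(m)},a^{(m')})$ is the component $\cC$ of a real formal power series solution of \eqref{DIA}.
\item For cubes with fixed labels and even integers $s=O(\sqrt{\log L})$,
\[
\big(\E\|\sM_0(x,y)\|_{(s)}^s\big)^{1/s}\le C\nu(x)\nu(y)+o(1),
\]
where $C$ is an absolute constant.
\end{enumerate}
\end{theorem}

\subsection{An upper bound}
Our diagrams are the molecules of \cite{DH1}. A \emph{diagram} is a finite directed multigraph in which each vertex has four legs, identified with the corners of a rectangle. Two opposite legs are incoming and the other two are outgoing. Some legs may be external. Each edge and each external leg carries an index $k\in\Z^3$ and a bounded weight $f(k/L)\ge0$, supported in a fixed ball. The \emph{value} of the diagram is the sum, over the internal indices, of the product of the weights and of a factor $\lambda\mathbf 1_{\cR_0}$ for each vertex.

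By Wick's theorem, a moment of tree sequences is the sum of the values of the diagrams obtained by pairing leaves. An edge formed by two leaves has weight $n_0$. On the other edges we insert continuous cutoffs that do not change the value.

At each vertex, the incoming and outgoing indices have the same sum. So every edge cut is even, and the two edges of a two-edge cut carry the same index. A \emph{strand} is a connected diagram with two external legs, possibly a bare edge. Its value is a function of their common index.

In a connected diagram without external legs, we call $v'$ a \emph{partner} of $v$ if the diagram consists of $v$, $v'$ and four strands, each joining $v$ to $v'$. A partner is unique, since it is the only vertex that no two-edge cut separates from $v$.

\begin{lemma}\label{graph}
Let $G$ be a connected diagram with $V\ge1$ vertices. Let $C$ depend only on the support and size of the weights.
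\begin{enumerate}
\item[(i)] If $G$ has $2j\ge2$ external legs, its value is at most $C^V\lambda^{j-1}$.
\item[(ii)] If $G$ has no external legs and some vertex has no partner, its value is at most $C^VL^{3-1/6}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We sum vertex by vertex. If $d$ legs of a vertex are already known, its contribution is, by Lemma \ref{count},
\begin{equation}\label{cost}
\lesssim L^3\lambda^{-1}\quad(d=0),\qquad \lesssim\lambda^{d-2}\quad(d=1,2,3),\qquad\lesssim\lambda\quad(d=4).
\end{equation}
We use the following fact \cite{LEC}. Let $o,t$ be adjacent vertices of a connected graph without loops or cut vertices. Then the vertices can be ordered with $o$ first and $t$ last, so that every other vertex has both an earlier and a later neighbor. Call such an order \emph{good}.

(i) Join all external legs to a new vertex $o$, which is not a cut vertex. Suppose that a vertex of $G$ has a loop or is a cut vertex. Then two adjacent corners of its rectangle carry the same index, and the value is zero. Otherwise take a good order starting at $o$. Only the last vertex has $d=4$, and $\sum d=2V+j$. So \eqref{cost} gives the exponent $\sum(d-2)-1=j-1$.

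(ii) Let $v$ have no partner. As long as there is a two-edge cut, replace its side not containing $v$ by a single edge. By (i), this edge has a bounded weight. We end with a diagram without two-edge cuts. If it has one vertex, its value is zero. It cannot have two vertices. So we may assume that $G$ is four-edge-connected and $V\ge3$. Then $G$ has no loop, cut vertex or triple edge, and every good order gives the bound $C^VL^3$.

First consider the terms in which a given vertex has a side of height at most $H$. Starting the order at that vertex, Lemma \ref{count}(iii) gains a factor $H/L$. In the remaining terms, Lemma \ref{count}(ii) gains $L^{-1/6}$ at every vertex with $d=2$. It remains to find a good order with such a vertex.

If $v_1,v_2$ are joined by a double edge, merge them. The new graph is four-edge-connected. Take a good order starting at the merged vertex, and separate it again. Then $v_2$ has $d=2$.

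If $G$ is simple, take any good order, and suppose that no vertex has $d=2$. Let $v_2$ be the first vertex with $d\ge3$. It is not the last vertex, for otherwise counting edges gives $2V=4+(V-2)$. So it has three earlier neighbors. The latest of them, $v_1$, has $d=1$. Orient all edges along the order, and then reverse the edge $v_1v_2$. By the choice of $v_1$, this creates no directed cycle. Any order compatible with the new orientation is good, and has $d=2$ at $v_1$.
\end{proof}

\subsection{Proof of Theorem \ref{diag}(1)}
We show by induction on $V$ that the value $F(k)$ of a strand with continuous weights converges uniformly to a function in $C_c(\R^3)$, evaluated at $k/L$. Close the strand by joining its external legs, and let $v$ be the vertex at one of them.

Suppose that $v$ has no partner. Then $\sum_kF(k)\lesssim L^{3-1/6}$. Since $\cR_0$ is translation invariant, translating $k$ amounts to translating the weights. By Lemma \ref{graph}(i), $F$ is thus equicontinuous as a function of $k/L$. As $F\ge0$, it tends to zero uniformly.

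Suppose that $v$ has a partner. The two vertices then carry the same rectangle, and
\begin{equation}\label{sunset}
F(k)=F_0(k)\,\lambda^2\sum_{(k,k_1,k_2,k_3)\in\cR_0}F_1(k_1)F_2(k_2)F_3(k_3)
\end{equation}
for four strands with fewer vertices. The induction hypothesis and \eqref{circle} give the convergence. This also shows that only strands with even $V$ can have a nonzero limit.

For higher moments, the diagrams all of whose components are strands add up to Wick's formula. The others are $O(\lambda)$ by Lemma \ref{graph}(i). \qed

\subsection{Proof of Theorem \ref{diag}(2)}
Let $\cG(\tau,\sigma)$ be the coefficientwise limit of $\E\,\partial a_k(\tau)/\partial a_k(\sigma)$, where the derivative is the complex linear part of the linearized formal flow. Its diagrams are trees with one distinguished unconjugated leaf, the \emph{hole}, and with the other leaves paired. The vertices between the root and the hole have times in $[\sigma,\tau]$. These diagrams are strands, so the limit exists locally uniformly in $\xi$.

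Each vertex carries a factor $\pm i$, and $V$ is even in the limit, so $\cC$ and $\cG$ are real. Regarding the leaf paired with $a_k(0)$ as a hole gives $\cC(0,\sigma)=n_0\cG(\sigma,0)$.

Now expand $i\,\E\,\cT_0(a,a,a)_k(\tau)\overline{a_k(\sigma)}$, and let $v$ be the root of the first tree. Only the diagrams in which $v$ has a partner $v'$ survive. Let $\rho$ be the time of $v'$.

Deleting $v$ and $v'$ from the two trees leaves seven pieces. The piece above $v'$ touches both $v$ and $v'$, so it is a strand by itself. It is a diagram of $\cG$ with hole at time $\rho$. The three subtrees below $v'$ are paired one by one with the other three pieces, which gives three diagrams of $\cC$. Conversely, every such choice gives a diagram in which $v'$ is the partner of $v$. Nothing is counted twice, since partners are unique.

The position of $v'$ determines whether it is conjugated. In each case, two matchings of the remaining legs respect the orientations. By \eqref{sunset}, the contributions are:
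\begin{itemize}
\item $v'$ in the second tree: $2\,i(-i)\int_0^\sigma\cT(\cC,\cC,\cC)(\tau,\rho)\,\cG(\sigma,\rho)\,d\rho$;
\item $v'$ below the first or third argument of $v$: $4\,i^2\int_0^\tau\cT(\cG,\cC,\cC)(\tau,\rho)\,\cC(\rho,\sigma)\,d\rho$;
\item $v'$ below the second argument of $v$: $2\,i(-i)\int_0^\tau\cT(\cC,\cG,\cC)(\tau,\rho)\,\cC(\rho,\sigma)\,d\rho$.
\end{itemize}
Therefore
\begin{equation}\label{Ceq}
\partial_\tau\cC(\tau,\sigma)=\int_0^\tau\Sigma(\tau,\rho)\cC(\rho,\sigma)\,d\rho+\int_0^\sigma\Gamma(\tau,\rho)\cG(\sigma,\rho)\,d\rho .
\end{equation}

For $\partial_\tau\cG$, the closing edge joins the root $v$ to the hole. The strand containing this edge contains no other leg of $v$, so the hole lies in a subtree below $v'$. Only the last two cases occur, with $\cG(\rho,\sigma)$ in place of $\cC(\rho,\sigma)$ and $\sigma\le\rho\le\tau$. This is the first equation of \eqref{DIA}. The second follows from \eqref{Ceq} by variation of constants. \qed

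\subsection{Proof of Theorem \ref{diag}(3)}
A diagram of $\E\tr(\sM_0^*\sM_0)^{s/2}$ consists of a ring of $s$ vertices, each carrying two trees. There are at most $(C's)^{C's}$ such diagrams, where $C'$ depends on $x,y$ and the cubes. By Lemma \ref{graph}(ii), those in which some ring vertex has no partner contribute at most $(C's)^{C's}L^{3-1/6}$, after increasing $C'$.

Suppose that every ring vertex $v$ has a partner $v'$. Then $v'$ is on the ring, since otherwise both ring legs of $v$ would be in one strand. The two arcs between $v$ and $v'$ lie in two of the strands. Each of the other two strands consists of one tree of $v$ paired with one tree of $v'$. A vertex on one arc has its partner on the same arc, so the partners form a noncrossing pairing of the ring.

There are at most $2^s$ such pairings, and at most $2^{s/2}$ ways to match the trees. For each choice, summing over the trees and the pairings of their leaves produces exact covariances of $x$ and $y$. Now remove adjacent partners one pair at a time. By Lemma \ref{count}(i), each pair costs at most $C\nu(x)^2\nu(y)^2$ with $C$ absolute, and the last index costs $O(L^3)$. Hence
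\[
\E\|\sM_0\|_{(s)}^s\le\big(C\nu(x)\nu(y)\big)^s+(C's)^{C's}L^{-1/6}.
\]
The $s$-th root of the last term tends to zero, since $s=O(\sqrt{\log L})$. \qed

\section{The resonant flow as a Lipschitz function of the data}\label{sec:lip}

Let $\gamma$ be the standard real Gaussian vector formed by the real and imaginary parts of $\sqrt2\,g_K$, for $K$ in the support of $n_0$. Let $D$ be the differential in $\gamma$.

A \emph{field} is a finitely supported sequence $x$ of polynomials in $\gamma$ with the following symmetry: replacing each $g_k$ by $e(\theta+k\cdot\vartheta)g_k$ replaces each $x_k$ by $e(\theta+k\cdot\vartheta)x_k$. The operations $\cT_\omega$ and $\cT_*$ map fields to fields. For fields $x,y$,
\begin{equation}\label{means}
\E x_k=0,\qquad\E x_ky_l=0,\qquad\E x_k\overline{y_l}=0\ \text{ if }k\ne l .
\end{equation}
Put $\|x\|_{\cL_p}=\sum_q\|Dx^{[q]}\|_p$. On $\cF$ we define three seminorms:
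\begin{align*}
\|x\|_\cV&=\sum_q\limsup_{L\to\infty}\nu(x^{[q]})=\big\|\cov(x,x)^{1/2}\big\|_Y,\\
\|x\|_\cB&=\sum_q\sup_{A\ge1}\limsup_{L\to\infty}\Big\|\,\|Dx^{[q]}\|_{(A\sqrt{\log L})}\Big\|_{A\log^3L},\\
\|x\|_\cX&=\sum_q\sup_{A\ge1}\limsup_{L\to\infty}\big\|Dx^{[q]}\big\|_{A\log^3L}.
\end{align*}
They measure the variance, the bulk of the singular values of $Dx$, and the largest singular value. The continuation principle rests on the following estimates.

\begin{theorem}\label{tame}
The three seminorms are finite, and $\|x\|_\cV+\|x\|_\cB\lesssim\|x\|_\cX$. For $x^1,x^2,x^3\in\cF$,
\begin{align}
\|\cT_0(x^1,x^2,x^3)\|_\cB&\lesssim\sum_j\|x^j\|_\cB\prod_{j'\ne j}\|x^{j'}\|_\cV,\label{tameB}\\
\|\cT_0(x^1,x^2,x^3)\|_\cX&\lesssim\sum_j\|x^j\|_\cX\prod_{j'\ne j}\big(\|x^{j'}\|_\cV+\|x^{j'}\|_\cB\big).\label{tameX}
\end{align}
The implicit constants are absolute.
\end{theorem}

\subsection{Comparison with Gaussian vectors}
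The Maurey--Pisier inequality \cite[Theorem 2.2]{Pi} reads as follows. Let $F$ be locally Lipschitz, with values in a finite-dimensional seminormed space and with $DF$ of polynomial growth. Let $\gamma'$ be an independent copy of $\gamma$. Then, for $p\ge1$,
\begin{equation}\label{MP}
\|F-\E F\|_p\le\tfrac\pi2\|DF(\gamma)\gamma'\|_p .
\end{equation}
Below, $\sg,\sg'$ are independent standard Gaussian vectors in $\ell^2$ of the relevant cubes, viewed as real spaces. If $\|A\|\le1$, then $\sg$ has the law of $A\gamma'$ plus an independent centered Gaussian vector. By Jensen's inequality, every seminorm $\Phi$ and every matrix $A$ therefore satisfy
\begin{equation}\label{contr}
\|\Phi(A\gamma')\|_p\le\|A\|\,\|\Phi(\sg)\|_p .
\end{equation}

\begin{lemma}\label{compare}
Let $x,y$ be fields, each supported in one cube. Let $\Phi$ be a seminorm, and $\mathfrak B$ a real-bilinear map into a normed space. If $2\le p_1,p_2\le P$ and $1/p=1/p_1+1/p_2$, then
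\begin{align}
\|\Phi(x)\|_{p_1}&\lesssim\|Dx\|_{p_1}\|\Phi(\sg)\|_{p_1},\label{lin}\\
\|\mathfrak B(x,y)-\E\mathfrak B(x,y)\|_p&\lesssim\|Dx\|_{p_1}\|Dy\|_{p_2}\|\mathfrak B(\sg,\sg')\|_P.\label{bil}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{lin}, use \eqref{MP}, and then \eqref{contr} conditionally on $\gamma$. For \eqref{bil}, inequality \eqref{MP} leaves $\mathfrak B(Dx\,\gamma',y)$ and a symmetric term. Conditionally on $\gamma$, the first has $L^p$ norm at most $\|Dx\|\Phi(y)$, where $\Phi(y)=\|\mathfrak B(\sg,y)\|_{L^P(\sg)}$. This is a seminorm in $y$, so H\"older's inequality and \eqref{lin} conclude.
\end{proof}

In particular, $\|x_k\|_{p_1}\lesssim\sqrt{p_1}\|Dx\|_{p_1}$, and $\big\|\|x\|_{\ell^\infty}\big\|_{p_1}\lesssim\sqrt P\|Dx\|_{p_1}$. Complex Gaussian vectors reduce to the real ones of Section \ref{sec:gauss} by splitting into real and imaginary parts.

\subsection{Bounds for general fields}
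Let $\sM^\tp$ be defined like $\sM_0$, using $\sT^\tp$. Put $\kappa_0=1$, $\kappa_*=\lambda P$, and $\kappa_\omega=P$ for integers $\omega\ne0$.

\begin{proposition}\label{unif}
With the exponents of Lemma \ref{compare}, and uniformly over fields $x,y$ and cubes in $\{|k|\le L^{10}\}$,
\begin{align}
\|\sM_\omega(x,y)\|_p&\lesssim\kappa_\omega\|Dx\|_{p_1}\|Dy\|_{p_2},\qquad\omega\in\Z\cup\{*\},\label{unif1}\\
\|\sM_0(x,y)-\sM^\tp(x,y)\|_p&\lesssim\nu(x)\nu(y)+o(1)\|Dx\|_{p_1}\|Dy\|_{p_2}.\label{unif2}
\end{align}
\end{proposition}

\begin{proof}
The matrix $\sM_*$ is diagonal, with norm at most $\lambda\|x\|_{\ell^\infty}\|y\|_{\ell^\infty}$. Adjacent corners in $\cR_\omega$ are distinct. So, by \eqref{means}, $\sM_\omega$ has mean zero for $\omega\in\Z$, as does its restriction to any subset of $\cR_\omega$. For $\omega\ne0$, \eqref{unif1} follows from \eqref{bil} and \eqref{nck2}. For $\omega=0$, it follows from \eqref{unif2}, \eqref{bil} and Theorem \ref{gauss}(1). It remains to prove \eqref{unif2}.

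Recall that $k,l$ are the matrix indices, and that $i,j$ are the indices of $x,y$. Call a pair of parallel sides an \emph{exchange direction} if each of these sides joins one of $k,l$ to one of $i,j$. There are one or two exchange directions. Call a direction \emph{low} if its height is at most $H$. Write
\[
\sT^0=\sT^\tp+\sum_\alpha\sT^{(\alpha)}+\sT',
\]
where $\alpha$ runs over the exchange directions, and $\sT^{(\alpha)}$ is the restriction of $\sT^0$ to the rectangles in which $\alpha$ is low.

\underline{The term $\sT'$.} Its entries are at most $\lambda$ in modulus. On its support some side has height at most $L/\Xi$. Moreover, either no exchange direction is low, or both directions are low. By Schur's test and Lemma \ref{count}(ii),(iii),
\[
\|\sT'\|_{kij|l}+\|\sT'\|_{k|lij}\lesssim\Xi^{-1/2},\qquad\|\sT'\|_{ki|lj}+\|\sT'\|_{kj|li}\lesssim L^{-1/6}.
\]
By \eqref{nck2} and \eqref{bil}, its contribution is $\lesssim P\,\Xi^{-1/2}\|Dx\|_{p_1}\|Dy\|_{p_2}$.

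\underline{The terms $\sT^{(\alpha)}$.} Say that $\alpha$ contains the side $(k,i)$. Give this side the label $\eta=(z,z\cdot k)$, where $z=i-k$ is low. Two distinct sides, oriented in the same way, form a rectangle exactly when they have the same label. Define
\[
U(x)_{k\eta}=\sqrt\lambda\;x_{k+z}\,\mathbf 1_{z\cdot k=c},\qquad\eta=(z,c).
\]
Up to conjugations and a relabeling of the columns of $U(y)$, the matrix of $\sT^{(\alpha)}$ is $U(x)U(y)^T$ minus the terms in which the two sides coincide. There are $\lesssim LH^2$ of the latter in each row and column. So they have norm $\lesssim L^{-2/3}\|x\|_{\ell^\infty}\|y\|_{\ell^\infty}$, which is acceptable.

The entry $(\eta,\eta')$ of $U(x)^*U(x)$ is $\lambda\sum\overline{x_i}x_{i'}$, summed over the pairs of sides $(k,i)$, $(k,i')$ with labels $\eta,\eta'$. By \eqref{means}, the mean of this matrix is diagonal, with entries $\lesssim\lambda L^2\nu(x)^2$. We bound the flattenings of its coefficient tensor by Schur's test. Given $\eta$ and either $i$ or $i'$, there are $\lesssim LH^2$ nonzero entries. Given $\eta$ alone, there are $\lesssim L^3H^2$. Given three indices, there is at most one. The same holds for $\eta'$. So the four norms in \eqref{nck2} are $\lesssim L^{-1/3}$. By \eqref{bil},
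\[
\|U(x)\|_{p_1}^2\lesssim\nu(x)^2+PL^{-1/3}\|Dx\|_{p_1}^2 .
\]
The same bound holds for $y$. Since $\nu(x)\lesssim\|Dx\|_2$, H\"older's inequality gives \eqref{unif2}.
\end{proof}

The derivative of $\cT_\omega(x^1,x^2,x^3)$ is a sum of products $\sM_\omega\,Dx^{j,[q_j]}$, up to conjugation. Given the three input cubes, only $O(1)$ output cubes occur. So \eqref{unif1} implies
\begin{equation}\label{tri}
\|\cT_\omega(x^1,x^2,x^3)\|_{\cL_p}\lesssim\kappa_\omega\prod_j\|x^j\|_{\cL_{p_j}},\qquad\frac1p=\sum_j\frac1{p_j},\quad 2\le p,\quad p_j\le P,
\end{equation}
for fields supported in $\{|k|\le L^9\}$.

\subsection{Proof of Theorem \ref{tame}}
We have $\|x_\bullet\|_\cX\lesssim\|\sqrt{n_0}\|_Y$, so \eqref{tri} shows that $\|\cdot\|_\cX$ is finite on $\cF$. It dominates $\|\cdot\|_\cV$ by \eqref{lin}. It dominates $\|\cdot\|_\cB$ because $Dx^{[q]}$ has rank $O(L^3)$.

Fix $x,y\in\cF$, four cube labels, and $A\ge1$. Put $P=A\log^3L$, and let $s=O(\sqrt{\log L})$ be an even integer with $s\ge A\sqrt{\log L}$. The norms of $Dx$ and $Dy$ in $L^{4P}$ are bounded as $L\to\infty$. Terms $o(1)$ may depend on all these choices. We claim that
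\begin{align}
\big\|\,\|\sM_0(x,y)\|_{(s)}\big\|_P&\lesssim\nu(x)\nu(y)+o(1),\label{claimB}\\
\|\sM^\tp(x,y)\|_P&\lesssim\big\|\,\|Dx\|_{(s)}\big\|_{2P}\,\big\|\,\|Dy\|_{(s)}\big\|_{2P}+o(1),\label{claimX}
\end{align}
with absolute constants. Together with the formula for $D\cT_0$ and the inequality $\|A_1A_2\|_{(s)}\le\|A_1\|_{(2s)}\|A_2\|_{(2s)}$, the first claim gives \eqref{tameB}. Together with \eqref{unif2}, the second gives \eqref{tameX}. The supremum over $A$ absorbs the doubling of the exponents.

\underline{Proof of \eqref{claimB}.} Let $f=\|\sM_0(x,y)\|_{(s)}$. Theorem \ref{diag}(3) bounds $\E f$, so it suffices to show that $f$ is concentrated. Define the seminorm $\Phi(y)=\sup_{\|w\|=1}\|\sM_0(w,y)\|_\HS$. Then $|\nabla f|$ is at most $CL^{-3/s}\|Dx\|\Phi(y)$ plus a symmetric term. The quantity $\Phi(\sg)$ is the norm of a Gaussian matrix with rows $(k,l)$ and columns $i$. So $\|\Phi(\sg)\|_{2P}\lesssim\sqrt P$ by \eqref{nck1}. By \eqref{MP} and \eqref{lin},
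\[
\|f-\E f\|_P\lesssim\sqrt P\,\|\nabla f\|_P=O(PL^{-3/s})=o(1).
\]

\underline{Proof of \eqref{claimX}.} Let $\Psi(y)$ be the supremum of $\|\sum\sT^\tp_{klij}y_jw_lE_{ki}\|_{S^4}$ over unit vectors $w$, and over the assignments of the letters to the corners that keep $j$ at the corner of $y$. This is a seminorm.

Let $J$ be a deterministic real-linear map into $\ell^2$ of the cube of $x$. At most $2^{-s}L^3$ of its singular values exceed $2\|J\|_{(s)}$. Hence $J=J_1+J_2$ with
\[
\|J_1\|\le2\|J\|_{(s)},\qquad\|J_2\|_{S^4}\le2^{-s/4}L^{3/4}\|J\| .
\]
For deterministic $y$, we apply \eqref{contr} to $J_1$ and \eqref{nck1} to $J_2$. Each flattening norm in \eqref{nck1} is a supremum over $w$ of the Hilbert--Schmidt norm of a product. One factor is $J_2$, and the other is one of the matrices defining $\Psi(y)$. By H\"older's inequality it is $\lesssim\Psi(y)\|J_2\|_{S^4}$. Thus
\begin{equation}\label{split}
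\begin{split}
\|\sM^\tp(J\gamma',y)\|_{L^P(\gamma')}\lesssim{}&\|J\|_{(s)}\|\sM^\tp(\sg,y)\|_{L^P(\sg)}\\
&+\sqrt P\,2^{-s/4}L^{3/4}\|J\|\,\Psi(y).
\end{split}
\end{equation}

By \eqref{MP}, it suffices to bound $\sM^\tp(Dx\,\gamma',y)$ and the symmetric term. Use \eqref{split} conditionally on $\gamma$, with $J=Dx$. By \eqref{lin} and Theorem \ref{gauss}(2), $\|\Psi(y)\|_{2P}=O(\Xi^CL^{-3/4})$. So the second term contributes $O(\sqrt P\,\Xi^C2^{-s/4})=o(1)$.

The first term contributes at most $\|\,\|Dx\|_{(s)}\|_{2P}\,\|\sM^\tp(\sg,y)\|_{2P}$. Applying \eqref{MP} conditionally on $\sg$, we have
\[
\|\sM^\tp(\sg,y)\|_{2P}\lesssim\|\sM^\tp(\sg,Dy\,\gamma')\|_{2P}.
\]
Now use \eqref{split} again, with the two arguments exchanged, with $J=Dy$, and with exponent $2P$. By the two parts of Theorem \ref{gauss}, the right side is $\lesssim\|\,\|Dy\|_{(s)}\|_{2P}+o(1)$. This proves \eqref{claimX}. \qed

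\section{Non-resonant terms and proof of Theorems \ref{main} and \ref{lifespan}}\label{sec:proof}

\subsection{Proof of Theorem \ref{lifespan}}
Let $\cX$ be the Banach space obtained from $\cF$ by dividing by the null vectors of $\|\cdot\|_\cX$ and completing. By Theorem \ref{tame}, the following extend continuously to $\cX$: the map $\cT_0$, the other two seminorms, and the map $\cov$ with values in $Y$. The equation
\[
\partial_\tau\ba=i\cT_0(\ba,\ba,\ba),\qquad\ba(0)=x_\bullet,
\]
has a real-analytic maximal solution in $\cX$ on an interval $[0,\tau^*)$. Put $\cC(\tau,\sigma)=\cov(\ba(\tau),\ba(\sigma))$.

\underline{Existence.} Let $\tau_0<\tau^*$. Then $\cC$ extends to a bounded holomorphic $Y$-valued function on $\mathcal U\times\mathcal U$, where $\mathcal U$ is a convex complex neighborhood of $[0,\tau_0]$. By \eqref{Tbound}, $\Sigma$ is linear in $\cG$, with $\|\Sigma\|_{L^\infty}\le B\|\cG\|_{L^\infty}$ for some $B$.

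Solve the first equation of \eqref{DIA} as a series in powers of this linear map, integrating along segments. The term of order $m$ is a sum of at most $4^m$ integrals, each bounded by $B^m|\tau-\sigma|^{2m}/(2m)!$. So we obtain a bounded holomorphic solution $\cG$ on $\mathcal U\times\mathcal U$. Its Taylor coefficients at the origin are determined by those of $\cC$. By Theorem \ref{diag}(2), $\cC$ and $\cG$ are real for real times, and the second equation of \eqref{DIA} holds near the origin. By analyticity it holds on $[0,\tau_0]^2$.

\underline{Decay and uniqueness.} The weights $\min(\langle\xi\rangle,R)^\ell$ are subadditive up to a constant independent of $R$. By \eqref{Tbound}, the weighted supremum of $\Gamma$ is at most $C\|\cC\|_Y^2$ times that of $\cC$. Gronwall's inequality in the second equation, followed by $R\to\infty$, bounds $\cC$ in $X^\ell$.

For two solutions, let $m_\cG(\tau)$ and $m_\cC(\tau)$ be the suprema of their differences, in $L^\infty$ and in $Y$, over times up to $\tau$. By \eqref{Tbound}, $m_\cG\lesssim\int_0^\tau(m_\cG+m_\cC)$ and $m_\cC\lesssim m_\cG+\int_0^\tau m_\cC$. So both vanish.

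\underline{Continuation.} Suppose that $\tau^*<\infty$ and that $\cC(\tau,\tau)$ is bounded in $X^\ell$ for $\tau<\tau^*$. Since $\ell/2>3$, the quantity $\|\ba(\tau)\|_\cV=\|\cC(\tau,\tau)^{1/2}\|_Y$ is bounded. By \eqref{tameB} and Gronwall's inequality, $\|\ba(\tau)\|_\cB$ is bounded. By \eqref{tameX} and Gronwall's inequality, $\|\ba(\tau)\|_\cX$ is bounded. This contradicts the maximality of $\tau^*$. \qed

\subsection{Oscillatory time integrals}
Under the hypothesis of Theorem \ref{main}, we now know that $\tau_0<\tau^*$ and $\cC=\cov(\ba,\ba)$. Set
\[
N=\lceil(\log L)^{3/2}\rceil,\qquad P=10N^2,\qquad\Theta=P\log L,\qquad W(\mu)=1+\Theta\min(1,|\mu|/\Lambda).
\]
By \eqref{range}, $\Lambda\gtrsim(\log L)^{10}$. Hence
\begin{equation}\label{small}
\Theta^2\log L/\Lambda\to0,\qquad\Theta\log\Lambda/\Lambda\to0 .
\end{equation}
The weight $W$ is even, and $W(\mu+\mu')\le W(\mu)W(\mu')$.

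Let $E$ be a finite-dimensional normed space and $\beta\ge0$. Let $\cW_\beta(E)$ be the space of functions on $[0,\tau_0]$ of the form
\[
f(\tau)=e^{\beta\tau}\int e(\mu\tau)\,d\mathfrak m(\mu),\qquad\|f\|_{\cW_\beta}=\inf\int W\,d\|\mathfrak m\|_E .
\]
In the scalar case, $\|f_1f_2\|_{\cW_\beta}\le\|f_1\|_{\cW_0}\|f_2\|_{\cW_\beta}$. By \eqref{small}, $\int W\langle\mu\rangle^{-2}d\mu\lesssim1$. Extending $f$ to a compactly supported function, we deduce
\begin{equation}\label{C2}
\|f\|_{\cW_0(E)}\lesssim_{\tau_0}\|f\|_{C^2([0,\tau_0];E)}.
\end{equation}
In particular the norms of $\cW_0$ and $\cW_\beta$ are equivalent, with a constant $C_\beta$ independent of $L$.

Put $\cI_\omega f(\tau)=i\int_0^\tau e(-\omega\Lambda\sigma)f(\sigma)\,d\sigma$ and $\cI_*=\cI_0$. Put $w_0=w_*=1$, and $w_\omega=\Theta$ otherwise. Then $\kappa_\omega\le w_\omega$ for all $\omega$, and $\kappa_\omega\le w_\omega/\log L$ for all $\omega\ne0$, including $\omega=*$. From now on, $\omega$ ranges over $*$ and the integers of size at most $L^{20}$.

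\begin{lemma}\label{time}
Fix $\beta\ge1$. For $L$ large and all $\mu\in\R$,
\[
\sum_\omega w_\omega\big\|\cI_\omega[e^{\beta\tau}e(\mu\tau)]\big\|_{\cW_\beta}\lesssim\beta^{-1}W(\mu),
\]
with an absolute constant.
\end{lemma}

\begin{proof}
With $\mu'=\mu-\omega\Lambda$, the function in question is $ie^{\beta\tau}\big(e(\mu'\tau)-e^{-\beta\tau}\big)/(\beta+2\pi i\mu')$. Now $e^{-\beta|\tau|}$ is the Fourier transform of a Cauchy probability density, so its $\cW_0$ norm is at most $2$ by \eqref{small}. The norm to be estimated is thus $\lesssim W(\mu')/(\beta+|\mu'|)$.

The terms $\omega=0,*$ are acceptable. The other terms with $|\mu'|\ge\Lambda/2$ add up to $O(\Theta^2\log L/\Lambda)=o(1)$. At most one integer $\omega\ne0$ has $|\mu'|<\Lambda/2$. If it exists, then $W(\mu)\ge\Theta/2$, while its term is $\lesssim\Theta(\beta^{-1}+\Theta/\Lambda)$.
\end{proof}

Let $\chi$ be the restriction to $\{|k|\le L^9\}$, and put $\cN=\sum_\omega\cI_\omega\,\chi\,\cT_\omega$. The Galerkin truncation of \eqref{profile} reads $\tilde a=a(0)+\cN(\tilde a,\tilde a,\tilde a)$. By \eqref{tri} and Lemma \ref{time},
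\begin{equation}\label{Nbound}
\|\cN(f_1,f_2,f_3)\|_{\cW_\beta(\cL_p)}\lesssim\beta^{-1}\|f_1\|_{\cW_\beta(\cL_{p_1})}\|f_2\|_{\cW_0(\cL_{p_2})}\|f_3\|_{\cW_0(\cL_{p_3})},
\end{equation}
and likewise with the roles of the $f_j$ permuted. The terms with $\omega\ne0$ obey this bound with an extra factor $1/\log L$.

\subsection{Proof of Theorem \ref{main}}
\underline{A first approximation.} Let $0<\delta<1$. Choose a polynomial $b(\tau)$ with coefficients in $\cF$ such that
\[
b(0)=x_\bullet,\qquad\|b-\ba\|_{C^2([0,\tau_0];\cX)}\le\delta .
\]
It is independent of $L$. Its coefficients span a finite-dimensional space, so \eqref{C2} and the definition of $\cX$ give $\|b\|_{\cW_0(\cL_P)}\le B$ for large $L$, with $B$ independent of $\delta$. Fix $\beta=C_1B^2+1$, where $C_1$ is a large absolute constant.

Put $b_0=b$ and $b_1=a(0)+\cN(b,b,b)-b$. The part $a(0)+\cI_0\cT_0(b,b,b)-b$ of $b_1$ is a polynomial with coefficients in $\cF$, of size $O(\delta)$ in $C^2([0,\tau_0];\cX)$. The rest of $b_1$ is $O(1/\log L)$ by \eqref{Nbound}. Hence $\|b_1\|_{\cW_\beta(\cL_{P/3})}\lesssim\delta$ for large $L$. Here and below, constants may depend on $\tau_0,B,\beta$, but not on $\delta$.

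\underline{An accurate approximation.} For $2\le m\le N$, define
\[
b_m=\sum_{m_1+m_2+m_3=m-1}\cN(b_{m_1},b_{m_2},b_{m_3}),\qquad\varepsilon_m=\|b_m\|_{\cW_\beta(\cL_{P/(2m+1)})},
\]
and define $\varepsilon_1$ by the same formula. These are fields supported in $\{|k|\le C_\delta NL\}$. The exponents match in \eqref{Nbound}, because $\sum(2m_j+1)=2m+1$. By the choice of $\beta$, the terms with two factors $b_0$ contribute at most $\varepsilon_{m-1}/16$. So $S_m=\sum_{j=1}^m4^j\varepsilon_j$ satisfies
\[
S_m\le4\varepsilon_1+\tfrac14S_{m-1}+C(S_{m-1}^2+S_{m-1}^3).
\]
For small $\delta$, it follows that $S_N\le8\varepsilon_1$. Put $\tilde b=\sum_{m\le N}b_m$. Then
\begin{equation}\label{close}
\|\tilde b-b\|_{\cW_0(\cL_{P/(2N+1)})}\lesssim\delta .
\end{equation}
The residual $\tilde r=a(0)+\cN(\tilde b,\tilde b,\tilde b)-\tilde b$ consists of the terms with $m_1+m_2+m_3\ge N$. Since $P/(6N+3)\ge N$, its norm in $\cW_\beta(\cL_N)$ is $\lesssim4^{-N}$.

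\underline{The Galerkin solution.} We now argue for each realization of the data. On sequences supported in $\{|k|\le L^9\}$, use the norm
\[
\|f\|_\cE=\sum_qe^{|q|/L}\|f^{[q]}\|_{\ell^2}.
\]
The weight is at most $2$ on the supports of $\tilde b$ and $\tilde r$. By Young's inequality, each $\cT_\omega$ has norm $\lesssim\lambda L^3\lesssim L$ for $\|\cdot\|_\cE$. So the same is true of $\cN$ on $\cW_\beta(\cE)$.

Let $\mathcal A$ be the linearization of $f\mapsto\cN(f,f,f)$ at $\tilde b$, acting on $\cW_\beta(\cE)$. Write $\tilde b=\int e(\mu\tau)\,y_\mu\,d\mathfrak m(\mu)$, with $\mathfrak m$ a positive measure and with fields $y_\mu$ nearly attaining the norm of $\tilde b$ in $\cW_0(\cL_{P/(2N+1)})$. By Lemma \ref{time},
\[
\|\mathcal A\|\lesssim\frac1\beta\iint W(\mu)W(\mu')\sum_{q,q'}\max\frac{\|\sM_\omega(y_\mu^{[q]},y_{\mu'}^{[q']})\|}{w_\omega}\,d\mathfrak m(\mu)\,d\mathfrak m(\mu'),
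\]
with an absolute constant. The maximum is over $\omega$, the free argument and the other two cubes. There are at most $L^C$ choices, which costs a factor at most $2$ in $L^N$. By \eqref{unif1} and \eqref{close}, the $L^N$ norm of the right side is at most $C(2B)^2/\beta\le1/20$, if $C_1$ is large and $\delta$ is small.

By \eqref{lin}, a field satisfies $\big\|\|x^{[q]}\|_{\ell^2}\big\|_N\lesssim\sqrt N\,L^{3/2}\|Dx^{[q]}\|_N$. Markov's inequality therefore shows that, outside an event of probability $e^{-N}$,
\[
\|\mathcal A\|\le\tfrac12,\qquad\|\tilde b\|_{\cW_0(\cE)}\le\tfrac12L^2,\qquad\|\tilde r\|_{\cW_\beta(\cE)}\le L^24^{-N}.
\]
Since $2^{-N}$ is smaller than any power of $1/L$, the equation for $v=\tilde a-\tilde b$ is then a contraction on the ball of radius $2^{-N}$ in $\cW_\beta(\cE)$. This gives a Galerkin solution $\tilde a$ with $\|\tilde a(\tau)-\tilde b(\tau)\|_\cE\lesssim2^{-N}$ on $[0,\tau_0]$.

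\underline{The true solution.} We have $\|\tilde a\|_\cE\le L^2$, and so $\|\tilde a\|_{\ell^1}\lesssim L^{7/2}$. Because of the exponential weight, $\tilde a$ solves \eqref{profile} up to an error of size $L^Ce^{-L^7}$ in $\ell^1$. On the ball of radius $L^4$ in $\ell^1$, the right side of \eqref{profile} is Lipschitz with constant $O(L^6)$. By Gronwall's inequality, $\|a-\tilde a\|_{\ell^1}\le e^{-L}$ on $[0,\tau_0]$.

On the exceptional event we use $|a_k(\tau)|\le\|a(0)\|_{\ell^2}$, whose moments grow polynomially in $L$. Combining these bounds with \eqref{close} and \eqref{lin}, we get, for every fixed $p$,
\[
\limsup_{L\to\infty}\ \sup_{\tau\le\tau_0}\ \sup_k\|a_k(\tau)-b_k(\tau)\|_p\lesssim_p\delta .
\]
The moments of $b_k$ are bounded independently of $\delta$. By Theorem \ref{diag}(1), the moments of $b$ obey Wick's formula in the limit, with covariance $\cov(b(\tau),b(\sigma))=\cC(\tau,\sigma)+O(\delta)$. Letting $\delta\to0$ proves \eqref{moments}. The case $r=1$ gives the convergence of the spectrum. \qed

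\end{document}
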